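\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Capp}{cap}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{esssup}
\DeclareMathOperator*{\essinf}{essinf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\DG}{\mathrm{DG}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\sub}{\subseteq}

\title{De Giorgi classes vs.\ Wiener's criterion on open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

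\begin{abstract}
We determine the boundary points of a bounded open subset of $\R^d$ at which all functions in the De Giorgi classes of order $p\in(1,d]$ attain their continuous Dirichlet data. For $p<d$ the answer is a Wiener-type series built from a new set function, which counts the layers of bounded energy that can be stacked around the complement. For $p=d$ it is a series of capacities of annular pieces of the complement. This answers questions of DiBenedetto and Gianazza: Wiener's criterion fails in De Giorgi classes, and a condition of power type can replace it if and only if $p=d$. For $p<d$, the exponential condition found by Ziemer in 1986 turns out to be optimal among conditions on the capacity density.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq2$, $p\in(1,d]$, let $O\sub\R^d$ be open and bounded, and let $h\in\W^{1,p}(\R^d)$ be continuous. A function $u$ with $u-h\in\W^{1,p}_0(O)$ lies in a \textbf{De Giorgi class} if there is $\gamma>0$ such that
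\begin{equation}\label{eq:DG}
\int_{O\cap B(x,r)}|\nabla(u-k)^\pm|^p\leq\frac{\gamma}{(R-r)^p}\int_{O\cap B(x,R)}|(u-k)^\pm|^p
\end{equation}
for all $x\in\R^d$, $0<r<R$ and all levels $k$ with $\pm(h-k)\leq0$ on $\partial O\cap B(x,R)$. No equation is involved. These classes contain the solutions to elliptic equations of $p$-growth with measurable coefficients as well as the quasiminimizers of the $p$-energy \cite{GG}, and their members are continuous in $O$ by De Giorgi's theorem \cite{DeG}. We call $x_0\in\partial O$ \textbf{DG-regular} if every such $u$, for every $h$ and $\gamma$, tends to $h(x_0)$ at $x_0$. Our aim is to find these points.

Put $B_j:=B(x_0,2^{-j})$ and consider the capacity densities
\[
\kappa_j:=2^{j(d-p)}\Capp_p(\overline{B_j}\setminus O;2B_j).
\]
Three conditions on these numbers, each stronger than the one before, appear in the literature:
\begin{enumerate}
\item[(W)] $\sum_j\kappa_j^{1/(p-1)}=\infty$.
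\item[(P)] $\sum_j\kappa_j^{s}=\infty$ for every $s>0$.
\item[(Z)] $\sum_j\exp\big(-a\kappa_j^{-1/(p-1)}\big)=\infty$ for every $a>0$.
\end{enumerate}
Wiener's condition (W) characterizes the regular points for $p$-harmonic functions \cite{Wiener,Mazya,KM}. The power condition (P) is sufficient for quasiminimizers, by results of DiBenedetto and Gianazza \cite{DG1} and J.~Bj\"orn \cite{Bjorn}. For De Giorgi classes, the best capacitary condition that we know of is Ziemer's exponential one \cite{Ziemer}. It takes the form (Z) when the constant $\gamma$ is allowed to vary. DiBenedetto and Gianazza \cite[Sec.~6]{DG2} asked whether (W), or at least a condition of power type, suffices in these classes.

What goes wrong can be seen for $p=2$ at the tip of a spine $\{x_3\geq0,\ |x'|\leq x_3\theta(x_3)\}$ removed from a ball in $\R^3$. We will show that the tip is DG-regular if and only if $\int_0\theta(t)^a\,\frac{dt}{t}=\infty$ for all $a>0$. For $\theta(t)=1/|\log t|$ this fails, although $\kappa_j$ decays only like $1/\log j$.

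\subsection*{The geometric framework}

Our starting point is the treatment of De Giorgi classes by B\"ohnlein, Ciani and Egert \cite[Sec.~8]{BCE}. For $p=2$ they obtain H\"older continuity at very rough boundaries from membership in the class and a uniform lower bound on the capacity density. In their shrinking lemma, which builds on ideas of DiBenedetto, the inequality \eqref{eq:DG} only serves to bound the energy in each layer between two consecutive levels. A capacitary Poincar\'e inequality with exponent below $p$ then forces the level sets to shrink from layer to layer.

We turn this layer bound into a definition. The \textbf{depth} $\dep(K;B)$ of a compact set $K\sub\overline B$ is the supremum of all $N\geq0$ for which some $f\in\W^{1,p}_0(2B)$ satisfies $f\geq N$ quasi-everywhere on $K$ and
\begin{equation}\label{eq:layer}
\int_{B(x,\rho)\cap\{t<f<t+1\}}|\nabla f|^p\leq\rho^{d-p}\qquad(x\in\R^d,\ \rho>0,\ t\in\R).
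\end{equation}
The smaller a set is, the deeper it is. Like capacity, depth is given by a variational problem that refers neither to $u$ nor to $\gamma$. It measures for how many layers the shrinking of level sets can be delayed. Our results fall into two parts.

\textbf{The characterization of regular points (Sections~\ref{sec:suff} to~\ref{sec:conformal}).} Let $A_j:=\overline{B_j}\setminus B_{j+1}$.

\begin{theorem}\label{thm:main}
Let $1<p<d$ and $x_0\in\partial O$. The following are equivalent.
\begin{enumerate}
\item[(i)] $x_0$ is DG-regular.
\item[(ii)] $\sum_j\exp\big(-a\dep(A_j\setminus O;B_j)\big)=\infty$ for every $a>0$.
\item[(iii)] $\sum_j\exp\big(-a\dep(\overline{B_j}\setminus O;B_j)\big)=\infty$ for every $a>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:conformal}
Let $p=d$. A point $x_0\in\partial O$ is DG-regular if and only if
\[
\sum_j\Capp_d(A_j\setminus O;2B_j)=\infty.
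\]
\end{theorem}

Sufficiency follows quickly from the weak Harnack inequality of DiBenedetto and Trudinger \cite{DT}. The main work is necessity, because we have to produce a discontinuous member of a De Giorgi class in an arbitrary open set. For $p<d$ we stack layers around the complement in each annulus, place them on a slowly increasing radial background, and repair the result by minimizing an energy that is written for the reciprocal of the height above the background. Two known ideas enter here. We raise the level from one scale to the next as Kilpel\"ainen and Mal\'y \cite{KM} do, and we pass from a one-sided barrier to a function with prescribed boundary values through an upper obstacle problem, as A.~Bj\"orn and Martio \cite[Lem.~6.3]{BM} do for quasiminimizers. Both theorems concern all $\gamma$ at once. We do not determine the optimal $a$ for a fixed $\gamma$.

\textbf{Conditions in terms of capacity (Section~\ref{sec:capacity}).} The two criteria settle what can be said with the numbers $\kappa_j$.

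\begin{theorem}\label{thm:capacity}
\leavevmode
\begin{enumerate}
\item[(i)] Let $p<d$ and let $(\eps_j)_j$ be a non-increasing sequence in $(0,1]$. There are bounded domains $O_1,O_2$, both with $\kappa_j\simeq\eps_j$ at the boundary point $0$, such that $0$ is DG-regular for $O_1$ if and only if {\rm(Z)} holds, and DG-regular for $O_2$ if and only if {\rm(P)} holds.
\item[(ii)] Let $1<q<p<d$. If {\rm(P)} holds for the densities of $q$-capacity, then $x_0$ is DG-regular.
\item[(iii)] Let $p=d$. If $\sum_j\kappa_j^s=\infty$ for some $s>\frac d{d-1}$, then $x_0$ is DG-regular. However, {\rm(W)} does not imply DG-regularity.
\end{enumerate}
\end{theorem}

Take $\eps_j=(\log(j+3))^{1-p}$ in (i). Then $0\in\partial O_1$ satisfies (P), so it is regular for all quasiminimizers, but it is not DG-regular. The point $0\in\partial O_2$ has comparable capacity densities and is DG-regular. Hence Ziemer's condition cannot be improved, and for $p<d$ the size of the $\kappa_j$ does not decide DG-regularity. We also deduce that Moser's logarithmic estimate fails in De Giorgi classes (Corollary~\ref{cor:log}), which answers another question from \cite[Sec.~3.1]{DG2}.

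\section*{Notation}

\begin{itemize}
\item We write $X\les Y$ if $X\leq CY$ with $C$ independent of the quantified parameters, and $X\simeq Y$ if also $Y\les X$. Constants may always depend on $d$ and $p$.
\item Functions are real-valued. The symbols $\wedge$ and $\vee$ denote minimum and maximum, and $(u-k)^-=(k-u)^+$. The concentric dilate of a ball $B$ is $cB$.
\item We take $x_0=0$ and put $r_j:=2^{-j}$ and $\sigma(x):=\log_2(1/|x|)$, so that $A_j=\{j\leq\sigma\leq j+1\}$. A function of one variable is identified with the radial function obtained by composing it with $\sigma$.
\item For compact $K\sub U$, the capacity $\Capp_q(K;U)$ is the infimum of $\|\nabla\varphi\|_q^q$ over $\varphi\in\mathrm C_c^\infty(U)$ with $\varphi\geq1$ on $K$. For a ball $B$ of radius $r$ and $K\sub\overline B$ we put $\kappa_q(K;B):=r^{q-d}\Capp_q(K;2B)$.
\end{itemize}

\section{De Giorgi classes and relevant function spaces}

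Sobolev functions are taken quasicontinuous, and `q.e.' refers to $p$-capacity. We use the following facts from \cite[Chap.~2 and Thm.~4.5]{HKM}. Capacity is countably subadditive, and points have capacity zero. The $0$-extension of a function in $\W^{1,p}_0(U)$ vanishes q.e.\ outside $U$. A function in $\W^{1,p}(\R^d)$ that vanishes q.e.\ on $\partial U$ restricts to an element of $\W^{1,p}_0(U)$. In particular, if $U$ is bounded and $\varphi\in\W^{1,p}_0(U)$ equals $1$ q.e.\ on $K$, then $\Capp_q(K;U)\leq\|\nabla\varphi\|_q^q$ for $1<q\leq p$. A function $u$ as in \eqref{eq:DG} is extended by $h$ outside $O$.

\begin{definition}
Let $U$ be open and $v\in\W^{1,p}_{\rm loc}(U)$. We write $v\in\DG^\pm(U)$ if, for some $\gamma$, the inequality \eqref{eq:DG} with the respective sign holds for $v$ with $U$ in place of $O$, for all $B(x,R)\sub U$ and all $k\in\R$. We call $v$ a \textbf{$Q$-quasisuperminimizer} in $U$ if
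\[
\int_{\{\varphi>0\}}|\nabla v|^p\leq Q\int_{\{\varphi>0\}}|\nabla(v+\varphi)|^p\qquad(0\leq\varphi\in\W^{1,p}_0(U)),
\]
and a \textbf{$Q$-quasisubminimizer} if $-v$ has this property.
\end{definition}

We need four published results. Apart from $d$ and $p$, the constants depend only on $\gamma$, on $Q$ and, in (i), on $\eps$.

\begin{proposition}\label{prop:known}
Let $B$ be a ball.
\begin{enumerate}
\item[(i)] If $0\leq v\in\DG^+(2B)$, then $\esssup_Bv\les(\fint_{2B}v^\eps)^{1/\eps}$ for every $\eps>0$.
\item[(ii)] There is $\eps>0$ such that $\fint_Bv^\eps\les(\essinf_Bv)^\eps$ if $0\leq v\in\DG^-(4B)$.
\item[(iii)] Quasisubminimizers belong to $\DG^+$ and quasisuperminimizers to $\DG^-$.
\item[(iv)] Let $U_1\sub U_2$ be open and let $v_i$ be a $Q$-quasisuperminimizer in $U_i$. Let $v:=v_1\wedge v_2$ in $U_1$ and $v:=v_2$ in $U_2\setminus U_1$. If $v\in\W^{1,p}_{\rm loc}(U_2)$, then $v$ is a $Q^2$-quasisuperminimizer in $U_2$.
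\end{enumerate}
\end{proposition}

Items (i) and (ii) are from \cite{DT}, see also \cite[Lem.~2.3 and 3.1]{DG2}. For (iii) see \cite{GG} or \cite[Thm.~7.1]{Giusti}, and (iv) is \cite[Thm.~4.1]{BM}.

\section{The geometric setup}

\subsection{Layers and depth}

For $f\in\W^{1,p}(U)$ let
\[
[f]_U^p:=\sup_{x\in\R^d,\ \rho>0,\ t\in\R}\ \rho^{p-d}\int_{U\cap B(x,\rho)\cap\{t<f<t+1\}}|\nabla f|^p
\]
and $[f]:=[f]_{\R^d}$, so that \eqref{eq:layer} reads $[f]\leq1$. Truncation does not increase this quantity. Since $\nabla f=0$ a.e.\ on each level set of $f$, we have
\begin{equation}\label{eq:thick}
\int_{U\cap B(x,\rho)\cap\{t<f<t+\ell\}}|\nabla f|^p\leq(\ell+1)[f]_U^p\,\rho^{d-p}\qquad(\ell>0),
\end{equation}
and hence $[\eps f]_U^p\leq2\eps^{p-1}[f]_U^p$ for $\eps\in(0,1]$. Depth is invariant under dilations and decreases when $K$ grows. In the definition of depth we can always assume $0\leq f\leq N$.

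\begin{lemma}[Shrinking lemma]\label{lem:shrink}
Let $B$ be a ball, $[f]_B\leq H$, and let $\mu$ be a median of $f$ on $B$. There are $C,c>0$ depending on $H$ such that
\[
|B\cap\{|f-\mu|>t\}|\leq C\e^{-ct}|B|\qquad(t>0).
\]
\end{lemma}

\begin{proof}
It suffices to get this bound with some constant in place of $\mu$, as that constant will be at bounded distance from $\mu$. By a bi-Lipschitz change of variables we may then replace $B$ by a cube $Q_0$. Let $Q\sub Q_0$ be a cube of side $\ell$ on which $f$ has median $\mu_Q$, and let $n\geq1$. The function $\varphi:=(f-\mu_Q)^+\wedge n$ vanishes on half of $Q$. Poincar\'e's inequality and \eqref{eq:thick} give
\[
n^p|Q\cap\{f\geq\mu_Q+n\}|\les\ell^p\int_Q|\nabla\varphi|^p\les nH^p|Q|.
\]
The same holds for $-f$. Since $p>1$, we can fix $n$ such that $|f-\mu_Q|\leq n$ on three quarters of every $Q$. By the theorem of John and Str\"omberg \cite{Str}, this implies $\|f\|_{\mathrm{BMO}(Q_0)}\les n$. The John--Nirenberg inequality finishes the proof.
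\end{proof}

If $f\in\W^{1,p}_0(2B)$, then its $0$-extension has median $0$ on $4B$. Therefore
\begin{equation}\label{eq:decay}
|\{f>t\}|\les\e^{-ct}|B|\qquad(t>0,\ f\in\W^{1,p}_0(2B),\ [f]\leq1).
\end{equation}
Such decay allows us to localize without losing the layer bound.

\begin{lemma}\label{lem:cutoff}
Let $B$ be a ball of radius $r$ and $H\geq1$. Let $f\geq0$ be bounded on $2B$ with $[f]_{2B}\leq H$ and $|\{f>t\}|\leq H\e^{-t/H}|B|$ for $t>0$. Let $\chi\colon\R^d\to[0,1]$ be Lipschitz with $|\nabla\chi|\leq H/r$ and $\chi=1$ outside $\frac32B$. There are $c=c(H)>0$ and $\tilde f\in\W^{1,p}_0(2B)$ such that $[\tilde f]\leq1$, $0\leq\tilde f\leq cf$, and
\[
\tilde f=cf\ \text{ on }\{\chi=0\},\qquad\tilde f=0\ \text{ on }\{\chi=1\}.
\]
\end{lemma}

\begin{proof}
Put $\eps:=1/(dH)$ and $f':=\eps f\wedge\log(1/\chi)$. It suffices to bound $[f']$, since then a small multiple of $f'$ will do. Where $f'=\eps f$, we use the bound for $[\eps f]_{2B}$. Let $S$ be the remaining part of a layer $\{t<f'<t+1\}$. On $S$ we have $|\nabla f'|\les\e^t/r$ and $f>t/\eps$, so that $|S|\les\e^{-dt}r^d$. Hence
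\[
\int_{S\cap B(x,\rho)}|\nabla f'|^p\les\e^{pt}r^{-p}\,|B(x,\rho)|^{1-\frac pd}|S|^{\frac pd}\les\rho^{d-p}.\qedhere
\]
\end{proof}

\subsection{Comparison with capacity}

The second estimate in (ii) below comes from H\"older's inequality on a single layer, as in \cite[Sec.~8]{BCE}.

\begin{proposition}\label{prop:compare}
Let $B$ be a ball of radius $r$, let $K\sub\overline B$ be compact and $N:=\dep(K;B)$.
\begin{enumerate}
\item[(i)] $\kappa_p(K;B)\les N^{1-p}$.
\item[(ii)] $|K|\les\e^{-cN}|B|$, and $\kappa_q(K;B)\les\e^{-c_qN}$ for $1<q<p$, where $c,c_q>0$.
\item[(iii)] Let $F\sub\overline B$ be compact and suppose that
\begin{equation}\label{eq:tube}
|B(x,\rho)\cap\{\dist(\cdot,F)<t\}|\leq Ht^p\rho^{d-p}\qquad(x\in\R^d,\ \rho,t>0).
\end{equation}
If $K\sub\{\dist(\cdot,F)\leq\theta r\}$ with $\theta\in(0,1)$, then $N\geq c(H)\log(1/\theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
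In (i) and (ii) we can assume $N>1$. Let $1\leq n<N$ and let $0\leq f\leq n$ be as in the definition of depth, with $f=n$ q.e.\ on $K$. Testing the capacity with $f/n$ and using \eqref{eq:thick} gives $\kappa_p(K;B)\les n^{1-p}$. The bound for $|K|$ follows from \eqref{eq:decay}. Testing with $(f-n+1)^+$, we get
\[
\Capp_q(K;2B)\leq\Big(\int_{\{n-1<f<n\}}|\nabla f|^p\Big)^{\frac qp}|\{f>n-1\}|^{1-\frac qp}\les r^{d-q}\e^{-c(1-\frac qp)n}.
\]
Now let $n\to N$. For (iii) consider $f:=\log^+\big(r/(\dist(\cdot,F)\vee\theta r)\big)$. It belongs to $\W_0^{1,p}(2B)$ and equals $\log(1/\theta)$ on $K$. On the layer $\{t<f<t+1\}$ we have $\dist(\cdot,F)\leq r\e^{-t}$ and $|\nabla f|\leq\e^{t+1}/r$. Thus $[f]^p\leq\e^pH$ by \eqref{eq:tube}, and a small multiple of $f$ is admissible.
\end{proof}

\section{From divergence to regularity}\label{sec:suff}

Let $u$ satisfy \eqref{eq:DG}, let $k>h(0)$ and choose $J$ such that $h\leq k$ on $B_J$. Then $(u-k)^+$ vanishes q.e.\ on $B_J\setminus O$. It belongs to $\DG^+(B_J)$: for non-negative levels this is \eqref{eq:DG}, and passing from level $0$ to a negative level only increases the right-hand side. By Proposition~\ref{prop:known}~(i), the numbers
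\[
S_j:=\esssup_{B_j}(u-k)^+\qquad(j>J)
\]
are finite. To prove DG-regularity it suffices to show $S_j\to0$, since $k>h(0)$ is arbitrary and the same argument applies to $-u$. For $j\geq J+4$ we put
\[
v_j:=S_{j-3}-(u-k)^+,\qquad m_j:=\essinf_{2B_j}v_j=S_{j-3}-S_{j-1}.
\]
Note that $0\leq v_j\in\DG^-(8B_j)$.

\begin{proposition}\label{prop:osc}
There is $a=a(d,p,\gamma)$ such that with $N_j:=\dep(\overline{B_j}\setminus O;B_j)$,
\[
S_{j-1}\leq(1-\e^{-aN_j})S_{j-3}\qquad(j\geq J+4).
\]
\end{proposition}

\begin{proof}
Let $\delta>0$ and $f:=\log\frac{v_j+\delta}{m_j+\delta}$, a bounded non-negative function on $2B_j$. For $\tau>0$ and balls with $B(x,2\rho)\sub8B_j$, the De Giorgi inequality at level $\e\tau$ gives
\[
\int_{B(x,\rho)\cap\{\tau<v_j+\delta<\e\tau\}}|\nabla f|^p\leq\tau^{-p}\int_{B(x,\rho)}|\nabla(\e\tau-v_j-\delta)^+|^p\les\rho^{d-p}.
\]
This applies to $2B_j$ and to all balls of radius at most $r_j$ that meet $2B_j$. Hence $[f]_{2B_j}\les1$. Proposition~\ref{prop:known}~(ii) for $v_j+\delta$ yields $|\{f>t\}|\les\e^{-\eps t}|B_j|$. We apply Lemma~\ref{lem:cutoff} with $\chi=0$ on $\overline{B_j}$. As $v_j=S_{j-3}$ q.e.\ on $\overline{B_j}\setminus O$, we obtain $c\log\frac{S_{j-3}+\delta}{m_j+\delta}\leq N_j$. Letting $\delta\to0$ gives $m_j\geq\e^{-N_j/c}S_{j-3}$, which is the claim.
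\end{proof}

\begin{proof}[\textbf{Proof of {\rm(ii)} $\Rightarrow$ {\rm(iii)} $\Rightarrow$ {\rm(i)} in Theorem~\ref{thm:main}}]
The first implication holds by monotonicity of depth. For the second one we multiply the inequalities of Proposition~\ref{prop:osc} and get
\[
S_n^2\leq S_{J+1}^2\exp\Big(-\sum_{j=J+4}^{n+1}\e^{-aN_j}\Big)\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of sufficiency in Theorem~\ref{thm:conformal}}]
Suppose that $S:=\lim S_j>0$. Then $m_j\to0$, so $\fint_{2B_j}v_j^\eps\to0$ by Proposition~\ref{prop:known}~(ii). Consequently, for large $j$ the function
\[
\varphi:=\big(1-\tfrac2S(u-k)^+\big)^+\in\W^{1,d}(B_J)
\]
vanishes on half of $A_j$. It equals $1$ q.e.\ on $A_j\setminus O$. We multiply it by a cut-off function that is $1$ on $A_j$ and supported in the ring $A_{j-1}\cup A_j\cup A_{j+1}$. Poincar\'e's inequality on this ring gives
\[
\Capp_d(A_j\setminus O;2B_j)\les\int_{A_{j-1}\cup A_j\cup A_{j+1}}|\nabla\varphi|^d,
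\]
and the right-hand side is summable.
\end{proof}

\section{From barriers to irregularity}

A dilation by a power of $2$ only shifts the index in our series. In this section and the next two we therefore assume $O\sub B_1$.

\begin{definition}\label{def:barrier}
We call $w\in\W^{1,p}(B_0)$ a \textbf{barrier} if there are integers $J,M\geq1$ and an increasing function $b\colon[0,\infty)\to[0,\frac14]$, whose increments $\lambda_j:=b(j+1)-b(j)>0$ satisfy $\lambda_j\simeq\lambda_{j+1}$, such that:
\begin{enumerate}
\item[(B1)] $b\leq w\leq1$, and $w=1$ q.e.\ on $\overline{B_J}\setminus O$.
\item[(B2)] $w\leq b(m+M)$ on at least half of $A_m$, for each $m\geq1$.
\item[(B3)] For $j\geq0$ and $k>b(j)$,
\[
\int_{B_j}|\nabla(k-w)^+|^p\les r_j^{d-p}\,(k-b(j)+\lambda_j)^p.
\]
\item[(B4)] For $k\in\R$ and $B=B(x,\rho)$ with $|x|\geq32\rho$ and $4B\sub B_0$,
\[
\int_B|\nabla(k-w)^+|^p\les\rho^{-p}\int_{4B}|(k-w)^+|^p.
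\]
\end{enumerate}
\end{definition}

Since $w\leq1$, it is enough to check (B3) and (B4) for $k\leq1$. Moreover, a bounded function in $\W^{1,p}_{\rm loc}(B_0\setminus\{0\})$ that satisfies (B3) belongs to $\W^{1,p}(B_0)$.

\begin{proposition}\label{prop:barrier}
If a barrier exists, then $0$ is not DG-regular.
\end{proposition}

\begin{proof}
Constants may depend on the barrier. By increasing $J$ we arrange that $\partial O\not\sub B_{J+1}$.

\textbf{(1) An inequality for $w$ on all balls.} Put $L:=2^{M+9}$. We claim that
\begin{equation}\label{eq:wDG}
\int_B|\nabla(k-w)^+|^p\les\rho^{-p}\int_{LB}|(k-w)^+|^p\qquad(B=B(x,\rho),\ LB\sub B_0).
\end{equation}
By (B4) we can assume $|x|<32\rho$. Choose $j$ with $33\rho\leq r_j<66\rho$ and let $m:=j-M-1$. Then $B\sub B_j$ and $B_{m-1}\sub LB$, so $m\geq1$. If $k\leq b(j)$, then the left-hand side vanishes by (B1). Otherwise, (B2) shows that $k-w\geq k-b(j)+\lambda_{j-1}$ on half of $A_m$, and \eqref{eq:wDG} follows from (B3).

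\textbf{(2) The function $u$.} Pick $h\in\mathrm C_c^\infty(B_{J+1})$ with $0\leq h\leq1$ and $h(0)=1$. Let $u$ be the unique minimizer of $\int_O|\nabla u|^p$ subject to $u-h\in\W^{1,p}_0(O)$ and $u\leq w$ in $O$. By (B1), the function $h\wedge w$ is a competitor. So is $u^+$, whence $u\geq0$. For $m\geq J$, properties (B1) and (B2) show that $u\leq w\leq\frac14$ on a subset of $O\cap A_m$ of positive measure. Thus $u$ does not tend to $h(0)$, and it remains to verify \eqref{eq:DG}.

Let $0\leq\eta\leq1$ be Lipschitz with compact support. By convexity, the functions $v_\pm:=u\mp\eta^p(u-k)^\pm$ satisfy
\begin{equation}\label{eq:convex}
|\nabla v_\pm|^p\leq(1-\eta^p)|\nabla u|^p+p^p|u-k|^p|\nabla\eta|^p\quad\text{on }\{(u-k)^\pm>0\}.
\end{equation}
If $h\leq k$ on $\partial O\cap\operatorname{supp}\eta$, then $v_+$ is a competitor. Hence \eqref{eq:convex} gives \eqref{eq:DG} with the sign $+$.

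\textbf{(3) The sign $-$.} As $u\geq0$, we can assume $k>0$. First, let $B$ be a ball of radius $\rho\leq\rho_0:=r_{J+2}/(4L)$ centered in $O$ such that $h\geq k$ on $\partial O\cap2LB$. Either $2LB\sub O$, or $2LB$ meets $B_{J+1}$ and is therefore contained in $B_J$. In both cases $(k-w)^+=0$ a.e.\ on $2LB\setminus O$.

Take $\eta=1$ on $B$, supported in $2B$, with $|\nabla\eta|\les1/\rho$. Then $v_-\wedge w$ is a competitor, and $\{v_->w\}\sub2B\cap\{w<k\}$. From \eqref{eq:convex}, \eqref{eq:wDG} and $u\leq w$ we obtain
\begin{align*}
\int_{O\cap B}|\nabla(k-u)^+|^p&\les\rho^{-p}\int_{O\cap2B}|(k-u)^+|^p+\int_{2B}|\nabla(k-w)^+|^p\\
&\les\rho^{-p}\int_{O\cap2LB}|(k-u)^+|^p.
\end{align*}

Now let $x,r,R,k$ be as in \eqref{eq:DG}. If $R-r\leq2$, we cover $O\cap B(x,r)$ by balls of radius $\rho_0\wedge\frac{R-r}{4L}$, centered in this set, whose $2L$-fold dilates have bounded overlap. These dilates lie in $B(x,R)$, and summation gives \eqref{eq:DG}. If $R-r>2$ and $B(x,r)$ meets $O$, then $\partial O\sub B(x,R)$. Since $h$ has a zero on $\partial O$, no level $k>0$ is admissible.
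\end{proof}

The same covering argument shows that $u$ satisfies \eqref{eq:DG} for concentric cubes, which is the form used in \cite{DG2}.

\section{Barriers for $p<d$}

In this section $p<d$, and we assume that the series in Theorem~\ref{thm:main}~(ii) converges for some $a$. We construct a barrier.

\subsection{The obstacle}

\begin{lemma}\label{lem:G}
There are $a\geq1$, numbers $n_j>0$ with $\sum_j\e^{-an_j}<\infty$ and functions $G_j\colon\R^d\to(0,1]$, $j\geq1$, such that $G_j=1$ outside $\overline{B_{j-1}}\setminus B_{j+2}$, $G_j=\e^{-2an_j}$ q.e.\ on $A_j\setminus O$, and
\[
\int_{B(x,\rho)\cap\{G_j<s\}}|\nabla G_j|^p\les s^p\rho^{d-p},\qquad\int_{\R^d}|\nabla G_j|^p\les n_j^{\frac{1-p}2}r_j^{d-p}
\]
for all $x\in\R^d$ and $\rho,s>0$. The implicit constants depend on $a$.
\end{lemma}

\begin{proof}
We take a function from the definition of depth with height $\frac12\big(j\wedge\dep(A_j\setminus O;B_j)\big)$. By \eqref{eq:decay} we can apply Lemma~\ref{lem:cutoff} to it, with $\chi=0$ on $A_j$ and $\chi=1$ on $B_{j+2}$. This produces $f_j$ with support in $\overline{B_{j-1}}\setminus B_{j+2}$, $[f_j]\leq1$, $0\leq f_j\leq n_j$ and $f_j=n_j$ q.e.\ on $A_j\setminus O$. Here $n_j$ is a fixed multiple of the chosen height, so $\sum_j\e^{-an_j}<\infty$ for some $a\geq1$.

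Put $F_j:=2af_j^2/n_j$ and $G_j:=\e^{-F_j}$. For $t\geq0$, the layer $\{t<F_j<t+1\}$ equals $\{\alpha<f_j<\beta\}$, where $2a\alpha^2=tn_j$ and $2a\beta^2=(t+1)n_j$. On it we have $|\nabla F_j|\leq\theta|\nabla f_j|$ with $\theta:=4a(\beta\wedge n_j)/n_j$. This number satisfies $\theta(\beta-\alpha)\leq2$, $\theta\leq4a$ and $\theta^2\leq8a(t+1)/n_j$. By \eqref{eq:thick},
\[
\int_{B(x,\rho)\cap\{t<F_j<t+1\}}|\nabla F_j|^p\leq(2+4a)\theta^{p-1}\rho^{d-p}\les\Big(1\wedge\frac{t+1}{n_j}\Big)^{\frac{p-1}2}\rho^{d-p}.
\]
Both estimates follow on multiplying by $\e^{-pt}$ and summing over consecutive layers.
\end{proof}

We fix two large integers in the proof of Lemma~\ref{lem:background}: first $M\geq4\vee\frac{2p}{d-p}$, depending only on $d$ and $p$, and then $J$. For $s\geq0$ let
\[
\Lambda(s):=\sum_{j\geq J}\e^{-an_j}2^{-|s-j|/M},\qquad b(s):=\frac1M\int_0^s\Lambda.
\]
We take $J$ so large that $\Lambda,b\leq\frac14$ and $\e^{an_j}\geq4$ for $j\geq J$. Note that
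\begin{equation}\label{eq:slow}
\Lambda(s')\leq2^{|s-s'|/M}\Lambda(s),\qquad|\nabla\Lambda(x)|,\ |\nabla b(x)|\leq\frac{2\Lambda(x)}{M|x|}.
\end{equation}
To a function $w\geq b$ on $B_0$ we attach
\[
z:=w-b+\Lambda,\qquad g:=\Lambda/z\in(0,1].
\]
The correspondence between $w$ and $g$ reverses order. By the chain rule,
\begin{equation}\label{eq:chain}
\nabla g-V(x,g)=-\frac{\Lambda}{z^2}\nabla w,\quad\text{where}\quad V(x,g):=g\frac{\nabla\Lambda}\Lambda+g^2\frac{\nabla(b-\Lambda)}\Lambda,
\end{equation}
and $|V(x,g)|\leq6g/(M|x|)$ by \eqref{eq:slow}.

The constant $w=1$ corresponds to $g_1:=\Lambda/(1-b+\Lambda)\leq\frac13$, and \eqref{eq:chain} gives $|\nabla g_1|\leq2g_1/|x|$. Our obstacle is
\[
\bar g:=g_1\vee\min_{j\geq J}G_j.
\]
Let $\psi$ be the function that corresponds to $\bar g$, so $b\leq\psi\leq1$. On $A_j$, $j\geq J$, we have $g_1\geq\frac14\e^{-an_j}\geq\e^{-2an_j}$. Therefore $\psi=1$ q.e.\ on $\overline{B_J}\setminus O$. We claim that
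\begin{align}
\int_{B_0\cap B(x,\rho)\cap\{\bar g<s\}}|\nabla\bar g|^p&\les s^p\rho^{d-p}\qquad(x\in\R^d,\ \rho,s>0),\label{eq:O1}\\
\int_{B_m}|\nabla\bar g|^p+\frac{(1-\bar g)^p}{|x|^p}&\leq\eps_J\,r_m^{d-p}\qquad(m\geq0),\label{eq:O2}
\end{align}
where $\eps_J\to0$ as $J\to\infty$. Indeed, a ball of radius $\rho$ meets the support of $1-G_j$ for boundedly many $j$ with $r_j\geq16\rho$. The remaining $j$ contribute at most a multiple of $s^p\sum_{r_j<16\rho}r_j^{d-p}$. Together with $\int_{B(x,\rho)}|y|^{-p}\,dy\les\rho^{d-p}$, which takes care of $g_1$, this proves \eqref{eq:O1}. For \eqref{eq:O2} we note that $|\nabla g_1|\leq3(1-\bar g)/|x|$ where $\bar g=g_1$. Then we sum the second estimate of Lemma~\ref{lem:G} over $j\geq J\vee(m-1)$, using Poincar\'e's inequality for $1-G_j$ and $n_j\to\infty$. Also, $\bar g=1$ near $\partial B_0$ if $J\geq2$.

\subsection{A minimization problem}

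Let $g$ minimize
\[
\int_{B_0}|\nabla g-V(x,g)|^p\qquad\text{subject to}\qquad g-1\in\W^{1,p}_0(B_0),\quad g_1\leq g\leq\bar g.
\]
The admissible set is closed, convex and contains $\bar g$. Since $|x|^{-1}\in\mathrm L^p(B_0)$, the functional is coercive, and $V(x,g_n)\to V(x,g)$ in $\mathrm L^p$ whenever admissible $g_n$ converge a.e.\ to $g$. So a minimizer exists by the direct method. From now on $w$ and $z$ belong to this $g$. Then $\psi\leq w\leq1$, which gives (B1).

\begin{lemma}\label{lem:layers}
For all $i\geq0$, $t>0$ and all balls $B$ of radius $\rho$,
\[
\int_{B\cap A_i\cap\{z<t\}}|\nabla w|^p\les t^p\rho^{d-p}.
\]
\end{lemma}

\begin{proof}
Let $s>0$ and let $\eta$ be a cut-off function for $B$ in $2B$. The competitor $g\vee(\bar g\wedge s\eta)$ differs from $g$ on $S:=\{g<\bar g\wedge s\eta\}$, where both are at most $s$. Minimality, \eqref{eq:O1} and the bound for $V$ yield
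\[
\int_S|\nabla g|^p\les\int_{B_0\cap2B\cap\{\bar g<s\}}|\nabla\bar g|^p+s^p\int_{2B}\big(|\nabla\eta|^p+|x|^{-p}\big)\les s^p\rho^{d-p}.
\]
On $(B\cap\{g<s\})\setminus S$ we have $g=\bar g$, and \eqref{eq:O1} applies directly. Since $|\nabla w|/z=|\nabla g-V(x,g)|/g$ by \eqref{eq:chain}, we conclude that
\[
\int_{B_0\cap B\cap\{s/2\leq g<s\}}\frac{|\nabla w|^p}{z^p}\les\rho^{d-p}\qquad(s>0).
\]
On $A_i$ we have $\Lambda\simeq\Lambda(i)$, so each set $A_i\cap\{t/2\leq z<t\}$ is covered by boundedly many of these layers. It remains to sum a geometric series.
\end{proof}

Next, we show that $w$ stays close to the background $b$. This is a De Giorgi iteration in which each step moves to the next smaller annulus.

\begin{lemma}\label{lem:background}
We can choose $M$ and $J$ such that {\rm(B2)} holds.
\end{lemma}

\begin{proof}
In this proof, constants depend only on $d$ and $p$. For $m\geq0$ let
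\[
k_m:=b(m+M),\qquad I_m:=\frac{|A_m\cap\{w>k_m\}|}{|A_m|},\qquad\Omega:=B_m\setminus\overline{B_{m+M-1}},
\]
and
\[
T(\tau):=\frac{(\tau-k_m)^+}{(\tau-k_m)^++\Lambda(m)}.
\]
On $\Omega$ we have $\frac12\Lambda(m)\leq\Lambda\leq2\Lambda(m)$ and $\frac1{2M}\Lambda(m)\leq k_m-b\leq2\Lambda(m)$. Hence $\Lambda/(\tau-b+\Lambda)^2\simeq T'(\tau)$ on $\Omega$ for $\tau>k_m$. By \eqref{eq:chain}, every $\tilde w\geq b$ with associated function $\tilde g$ satisfies
\begin{equation}\label{eq:freeze}
|\nabla\tilde g-V(x,\tilde g)|\simeq|\nabla T(\tilde w)|\qquad\text{a.e.\ on }\Omega\cap\{\tilde w\geq k_m\}.
\end{equation}
On $\Omega\cap\{\psi>k_m\}$ we have $1-\bar g\geq1/(4M+1)$, and thus $|V(x,\bar g)|\les(1-\bar g)/|x|$. So \eqref{eq:freeze} and \eqref{eq:O2} give
\begin{equation}\label{eq:small}
\int_\Omega|\nabla T(\psi)|^p\les\eps_J\,r_m^{d-p}.
\end{equation}

Let $m\geq1$. Let $\eta$ be the radial function that equals $1$ on $B_{m+1}\setminus B_{m+M-2}$, vanishes outside $\Omega$, and is affine in $|x|$ on the two remaining annuli. Define
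\[
\tilde w:=w\wedge\big(\psi\vee T^{-1}((1-\eta)\wedge T(1))\big),
\]
where $T^{-1}\colon[0,1)\to[k_m,\infty)$. Since $\psi\leq\tilde w\leq w$, with $\tilde w=w$ outside $\Omega$, this function corresponds to a competitor. It differs from $w$ on
\[
S:=\{T(\psi)\vee(1-\eta)<T(w)\}\sub\Omega\cap\{w>k_m\}.
\]
There we have $\tilde w\geq k_m$ and $T(\tilde w)=T(\psi)\vee(1-\eta)$. Minimality and \eqref{eq:freeze} lead to
\[
\int_S|\nabla T(w)|^p\les\int_\Omega|\nabla T(\psi)|^p+\int_{\{w>k_m\}}|\nabla\eta|^p.
\]
Let $\varphi:=(T(w)-1+\eta)^+\in\W^{1,p}_0(\Omega)$. On $\{\varphi>0\}\setminus S$ we have $T(w)=T(\psi)$. With $\delta:=2^{-M(d-p)}$ and \eqref{eq:small} we arrive at
\[
\int|\nabla\varphi|^p\les(I_m+\delta+\eps_J)\,r_m^{d-p}.
\]
Here $I_m$ comes from $\nabla\eta$ on the outer annulus and $\delta$ from $\nabla\eta$ on the inner one. As $k_{m+1}-k_m\geq\Lambda(m)/(4M)$, we have $\varphi\geq1/(4M+1)$ on $A_{m+1}\cap\{w>k_{m+1}\}$. Sobolev's inequality with $p^*:=dp/(d-p)$ now gives
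\begin{equation}\label{eq:iterate}
I_{m+1}\leq CM^{p^*}(I_m+\delta+\eps_J)^{p^*/p}.
\end{equation}
For $m=0$ we take $\eta=1$ up to $\partial B_0$. This is possible because $w=0$ on $\partial B_0$, and it yields \eqref{eq:iterate} without the term $I_0$.

Since $\delta$ is exponentially small in $M$ and $p^*>p$, we can fix $M$ such that $CM^{p^*}(3\delta)^{p^*/p}\leq\delta\leq\frac12$. Then we fix $J$ such that $\eps_J\leq\delta$. By induction, $I_m\leq\delta$ for all $m\geq1$.
\end{proof}

From here on, constants may depend on $M$. In particular, $\lambda_j\simeq\Lambda(j)$.

\begin{lemma}\label{lem:B34}
The function $w$ satisfies {\rm(B3)} and {\rm(B4)}.
\end{lemma}

\begin{proof}
\textbf{(1) Property (B3).} On $A_i\cap\{w<k\}$, $i\geq j$, we have $z<k-b(j)+2\Lambda(i)$. By Lemma~\ref{lem:layers} and \eqref{eq:slow},
\[
\int_{B_j}|\nabla(k-w)^+|^p\les\sum_{i\geq j}\big(k-b(j)+2^{\frac{i-j}M}\Lambda(j)\big)^pr_i^{d-p}.
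\]
As $M\geq2p/(d-p)$, the claim follows.

\textbf{(2) Property (B4).} Let $B=B(x,\rho)$ be as in (B4). On $4B$ we have $\Lambda\simeq\Lambda(x)$, and $b$ oscillates by at most $\Lambda(x)$. With $\beta:=\inf_{4B}b-\Lambda(x)$ it follows that $\tau-b+\Lambda\simeq\tau-\beta$ on $4B$ whenever $\tau\geq b$. Put $v:=w-\beta\simeq z$. Then $[\log v]_{4B}\les1$ by Lemma~\ref{lem:layers}.

For every $\tilde w\geq b$, the integrand of our functional is comparable on $4B$ to $\Lambda(x)^p|\nabla(\tilde w-\beta)^{-1}|^p$. Given $0\leq\varphi\in\W^{1,p}_0(4B)$, the equation
\[
(\tilde w-\beta)^{-1}=(1/v-\varphi)\vee(1-\beta)^{-1}
\]
defines a function with $w\leq\tilde w\leq1$, hence a competitor. Since $\nabla v=0$ a.e.\ on $\{w=1\}$, minimality shows that $1/v$ is a quasisubminimizer in $4B$ with a uniform constant. Thus $1/v\in\DG^+(4B)$.

Let $\mu$ be a median of $v$ on $4B$. Lemma~\ref{lem:shrink} for $\log v$ gives $\fint_{4B}(\mu/v)^\eps\les1$ for some $\eps>0$. Proposition~\ref{prop:known}~(i) for $1/v$ then shows that $v\gtrsim\mu$ on $2B$. We have to prove
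\[
\int_B|\nabla(\ell-v)^+|^p\les\rho^{-p}\int_{4B}|(\ell-v)^+|^p\qquad(\ell>0).
\]

\textbf{(2.1) $\ell\geq2\mu$.} The left-hand side is at most $C\ell^p\rho^{d-p}$ by Lemma~\ref{lem:layers}. On half of $4B$ we have $\ell-v\geq\ell/2$, so the estimate holds.

\textbf{(2.2) $\ell<2\mu$.} On $2B\cap\{v<\ell\}$ we have $v\simeq\ell\simeq\mu$. On this set, $|\nabla v|\simeq\mu^2|\nabla(1/v)|$ and $\ell-v\simeq\mu^2(1/v-1/\ell)$. The estimate is therefore the De Giorgi inequality for $1/v$ at level $1/\ell$.
\end{proof}

\begin{proof}[\textbf{Proof of {\rm(i)} $\Rightarrow$ {\rm(ii)} in Theorem~\ref{thm:main}}]
If (ii) fails, then $w$ is a barrier by Lemmas~\ref{lem:background} and~\ref{lem:B34}. Now Proposition~\ref{prop:barrier} applies.
\end{proof}

\section{Barriers for $p=d$}\label{sec:conformal}

For $p=d$ the function $|x|^{-p}$ is not integrable at the origin, and the previous construction breaks down. In exchange, Sobolev functions are continuous on almost every sphere, which allows us to glue local pieces. These pieces will be powers of superminimizers, that is, of $1$-quasisuperminimizers. The following lemma is a form of Picone's inequality.

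\begin{lemma}\label{lem:picone}
Let $U$ be bounded, let $H\in\W^{1,d}(U)$ be a bounded superminimizer with $H\geq1$, and let $\alpha\geq1$. Then $H^\alpha$ is an $\alpha^{d-1}$-quasisuperminimizer in $U$.
\end{lemma}

\begin{proof}
Let $0\leq\varphi\in\W^{1,d}_0(U)$. By truncation we can assume that $\varphi$ is bounded. Put $y:=H^\alpha$, $v:=y+\varphi$ and $s:=v/y$. Testing $-\Delta_dH\geq0$ with $(v^d-y^d)H^{1-d}$ gives
\[
\int_{\{\varphi>0\}}\Big(d+\frac{d-1}\alpha(s^d-1)\Big)|\nabla y|^d\leq\int_{\{\varphi>0\}}d\,s^{d-1}|\nabla y|^{d-1}|\nabla v|.
\]
By Young's inequality, the integrand on the right is at most $\frac{d-1}\alpha s^d|\nabla y|^d+\alpha^{d-1}|\nabla v|^d$. It remains to note that $d-\frac{d-1}\alpha\geq1$.
\end{proof}

\begin{proof}[\textbf{Proof of necessity in Theorem~\ref{thm:conformal}}]
Assume that the numbers $c_i:=\Capp_d(A_i\setminus O;2B_i)$ are summable. We construct a barrier with $M=2$. Below, $o(1)$ refers to $J\to\infty$, uniformly in $j\in\mathbb Z$.

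\textbf{(1) The background.} Let $\alpha:=2d$ and
\[
\Lambda_j:=\sum_{i\geq J}(c_i+2^{-i})\big(\tfrac23\big)^{|i-j|}.
\]
Then $\frac23\leq\Lambda_{j+1}/\Lambda_j\leq\frac32$ and $\sum_j\Lambda_j=o(1)$. Put
\[
\ell_j(s):=s-j+3,\qquad\beta_j:=(4^\alpha-3^\alpha)\sum_{i<j}\Lambda_i-3^\alpha\Lambda_j,\qquad P_j:=\beta_j+\Lambda_j\ell_j^\alpha.
\]
We have $P_j(j+1)=P_{j+1}(j+1)$. So $b:=P_j$ on $[j,j+1]$ defines a continuous, positive and increasing function with $\lambda_j\simeq\Lambda_j$ and $b=o(1)$. On $[j,j+2]$ we have $P_j'/P_{j+1}'\geq\frac23(\frac54)^3>1$. Hence $b=P_j\wedge P_{j+1}$ there, and
\begin{equation}\label{eq:cross}
P_{j+1}-P_j\gtrsim\Lambda_j\ \text{ on }[j+\tfrac23,j+\tfrac56],\qquad P_j-P_{j+1}\gtrsim\Lambda_j\ \text{ on }[j+\tfrac76,j+\tfrac43].
\end{equation}

\textbf{(2) The local pieces.} Let $\Omega_j:=\{j-2<\sigma<j+3\}$. On this ring, $\ell_j$ is $d$-harmonic with values in $[1,6]$. Cutting off almost optimal test functions for the $c_i$, we find a Lipschitz function $0\leq\varphi_j\leq1$ with compact support in $\Omega_j$ such that $\|\nabla\varphi_j\|_d^d\les\Lambda_j$ and $\varphi_j=1$ on $A_i\setminus O$ for $i\geq J$, $|i-j|\leq1$. Put $T_j:=(2/\Lambda_j)^{1/\alpha}$, so that $\|T_j\nabla\varphi_j\|_d=o(1)$.

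Let $H_j$ minimize $\|\nabla H\|_d$ subject to $H-\ell_j\in\W^{1,d}_0(\Omega_j)$ and $H\geq T_j\varphi_j$. It is a bounded superminimizer, and $H_j\geq\ell_j$ by the comparison principle. Using the competitor $\ell_j+T_j\varphi_j$ and the minimality of $\ell_j$, we obtain for the norms on $\Omega_j$ that
\[
\|\nabla\ell_j\|_d\leq\|\tfrac12\nabla(H_j+\ell_j)\|_d\leq\|\nabla H_j\|_d\leq\|\nabla\ell_j\|_d+o(1).
\]
The number $\|\nabla\ell_j\|_d$ does not depend on $j$. By uniform convexity,
\begin{equation}\label{eq:close}
\|\nabla(H_j-\ell_j)\|_d=o(1).
\end{equation}
The competitor $H_j\wedge(6\vee T_j\varphi_j)$ shows that
\begin{equation}\label{eq:high}
\int_{\{H_j>6\}}|\nabla H_j|^d\leq\|T_j\nabla\varphi_j\|_d^d\les\Lambda_j^{1/2}.
\end{equation}
Define $w_j:=\beta_j+\Lambda_jH_j^\alpha\geq P_j$. For large $J$ we have $w_j\geq1$ on $\{\varphi_j=1\}$. By Lemma~\ref{lem:picone}, $w_j$ is a quasisuperminimizer in $\Omega_j$ with a uniform constant.

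\textbf{(3) Gluing.} On spheres in $\R^d$, the space $\W^{1,d}$ embeds into $\mathrm L^\infty$. By \eqref{eq:close}, Poincar\'e's inequality and Fubini's theorem, there are $s_j^-\in(j+\frac23,j+\frac56)$ and $s_j^+\in(j+\frac76,j+\frac43)$ such that the traces of $H_j-\ell_j$ and $H_{j+1}-\ell_{j+1}$ on $\{\sigma=s_j^\pm\}$ are uniformly $o(1)$. For large $J$, \eqref{eq:cross} implies $w_j<w_{j+1}$ on $\{\sigma=s_j^-\}$ and $w_{j+1}<w_j$ on $\{\sigma=s_j^+\}$. Hence
\[
w:=\begin{cases}w_j&\text{if }s_{j-1}^+\leq\sigma\leq s_j^-,\\ w_j\wedge w_{j+1}&\text{if }s_j^-<\sigma<s_j^+\end{cases}
\]
belongs to $\W^{1,d}_{\rm loc}(\R^d\setminus\{0\})$. We claim that $w\wedge1$ is a barrier.

Property (B1) holds by construction. On $A_j$ we have $w\leq w_j$, so (B2) follows from \eqref{eq:close} and Poincar\'e's inequality. By Proposition~\ref{prop:known}~(iv), $w$ is a quasisuperminimizer with a uniform constant in each of the rings $\{s_{j-1}^+<\sigma<s_j^+\}$ and $\{s_j^-<\sigma<s_{j+1}^-\}$. If $B$ is as in (B4), then $\sigma$ varies by less than $\frac13$ on $2B$, so $2B$ lies in one of these rings. This gives (B4).

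\textbf{(4) Property (B3).} Let $k\leq1$. On $\{w_j<k\}$ we have $\Lambda_j\leq\Lambda_jH_j^\alpha<t:=k-\beta_j\leq2$. Splitting this set at $H_j=6$ and using \eqref{eq:close} and \eqref{eq:high}, we get
\[
\int_{\{w_j<k\}}|\nabla w_j|^d\les\Lambda_j^d+\big(\Lambda_j^{\frac1\alpha}t^{1-\frac1\alpha}\big)^d\Lambda_j^{\frac12}=\Lambda_j^d+\Lambda_jt^{d-\frac12}\les\Lambda_jt^{d-1}.
\]
On $A_i$, the function $w$ agrees at each point with one of $w_{i-1},w_i,w_{i+1}$, and $w\geq b(i)$. Therefore
\[
\int_{B_j}|\nabla(k-w)^+|^d\les\sum_{i\geq j,\ b(i)<k}\lambda_i\,(k-b(i)+\lambda_i)^{d-1}.
\]
The $\lambda_i$ with $i>j$ and $b(i)<k$ add up to at most $C(k-b(j))$, because $\lambda_i\les\lambda_{i-1}$. This proves (B3), and Proposition~\ref{prop:barrier} completes the proof.
\end{proof}

\section{Conditions in terms of capacity}\label{sec:capacity}

By Proposition~\ref{prop:compare}~(i), condition (Z) implies (iii) in Theorem~\ref{thm:main}. For $p<d$ this recovers Ziemer's theorem. We now show that it is sharp.

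\begin{proof}[\textbf{Proof of Theorem~\ref{thm:capacity}}]
Let $x_j:=\frac34r_je_1$. All our examples have the form
\[
O=B(0,2)\setminus\Big(\{0\}\cup\bigcup_{j\geq0}E_j\Big),
\]
where $E_j\sub\overline{B(x_j,r_j/8)}$ is a finite union of disjoint closed cubes or balls. Such a set is a domain with $0\in\partial O$ and $A_j\setminus O=E_j$.

\textbf{Proof of (i).} Since $p<d$ and $(\eps_j)_j$ is non-increasing, subadditivity shows that $\kappa_p(E_j;B_j)\simeq\eps_j$ for all $j$ implies $\kappa_j\simeq\eps_j$.

For $O_1$ we use the Cantor set $F=\bigcap_nF_n$ from Appendix~\ref{sec:app}. Let $n_j:=\lceil\eps_j^{-1/(p-1)}\rceil$ and let $E_j$ be a similar copy of $F_{n_j}$ with center $x_j$ and diameter $r_j/4$. Condition \eqref{eq:tube} is invariant under similarities. By Lemma~\ref{lem:cantor} and Proposition~\ref{prop:compare}~(iii),
\[
\dep(E_j;B_j)\gtrsim n_j\qquad\text{and}\qquad\kappa_p(E_j;B_j)\gtrsim n_j^{1-p}.
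\]
Proposition~\ref{prop:compare}~(i) reverses both inequalities. Hence $\kappa_j\simeq\eps_j$, and (ii) in Theorem~\ref{thm:main} is equivalent to (Z).

For $O_2$ let $E_j$ be the closed ball around $x_j$ of radius $\eps_j^{1/(d-p)}r_j/8$. Then $\kappa_p(E_j;B_j)\simeq\eps_j$. A single point satisfies \eqref{eq:tube}, so Proposition~\ref{prop:compare}~(ii) and (iii) give $\dep(E_j;B_j)\simeq1+\log(1/\eps_j)$. Now (ii) in Theorem~\ref{thm:main} is equivalent to (P).

\textbf{Proof of (ii).} By Proposition~\ref{prop:compare}~(ii), the $j$-th term in Theorem~\ref{thm:main}~(iii) is bounded from below by a multiple of $\kappa_q(\overline{B_j}\setminus O;B_j)^{a/c_q}$.

\textbf{Proof of (iii).} Suppose that $0$ is not DG-regular. By Theorem~\ref{thm:conformal}, the numbers $c_i:=\Capp_d(A_i\setminus O;2B_i)$ are summable. Let $c_j^*:=\sup_{n\geq1}\frac1n\sum_{i=j}^{j+n-1}c_i$. Subadditivity gives
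\[
\kappa_j\leq\Capp_d(\overline{B_{j+n}};2B_j)+\sum_{i=j}^{j+n-1}c_i\les n^{1-d}+nc_j^*\qquad(n\geq1).
\]
Optimizing in $n$, we find $\kappa_j\les(c_j^*)^{(d-1)/d}$. By the maximal theorem, $(c_j^*)_j\in\ell^t$ for all $t>1$. Thus $\sum_j\kappa_j^s<\infty$ for all $s>\frac d{d-1}$.

For the counterexample let $E_k:=\overline{B(x_k,2^{-k}r_k/8)}$ if $k$ is a power of $2$, and $E_k:=\varnothing$ otherwise. For powers of $2$ we have $c_k\simeq k^{1-d}$. So $(c_k)_k$ is summable and $0$ is not DG-regular. On the other hand, if $k/2<j\leq k$ for such $k$, then $\kappa_j\geq\Capp_d(E_k;B(x_k,3r_j))\simeq j^{1-d}$. Hence (W) holds.
\end{proof}

\begin{example}
Let $1<p\leq d-1$ and let $\theta\colon[0,1]\to[0,\frac12]$ be continuous, non-decreasing and positive on $(0,1]$. Consider
\[
O:=B(0,1)\setminus\{(x',x_d):0\leq x_d\leq1,\ |x'|\leq x_d\theta(x_d)\}.
\]
For $j\geq1$, the set $A_j\setminus O$ lies within distance $\theta(r_j)r_j$ of a line segment, and segments satisfy \eqref{eq:tube}. Moreover, $|A_j\setminus O|\gtrsim\theta(r_{j+1})^{d-1}r_j^d$. Proposition~\ref{prop:compare} gives
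\[
\log\frac1{\theta(r_j)}\les\dep(A_j\setminus O;B_j)\les\log\frac1{\theta(r_{j+1})}.
\]
By Theorem~\ref{thm:main}, the tip is DG-regular if and only if $\int_0\theta(t)^a\,\frac{dt}t=\infty$ for all $a>0$.
\end{example}

\begin{corollary}\label{cor:log}
Let $p<d$. There is $\gamma$ for which no constant $C$ satisfies
\[
\int_B|\nabla\log v|^p\leq Cr^{d-p}
\]
for all balls $B$ of radius $r$ and all positive $v\in\DG^-(2B)$ with constant $\gamma$.
\end{corollary}

\begin{proof}
Suppose that such a constant exists for every $\gamma$. Then the function $f$ in the proof of Proposition~\ref{prop:osc} satisfies $\int_{2B_j}|\nabla f|^p\les r_j^{d-p}$. By the decay of its level sets we also have $\int_{2B_j}f^p\les r_j^d$. Multiplying $f$ by a cut-off function and testing the capacity, we obtain
\[
\kappa_j\Big(\log\frac{S_{j-3}+\delta}{m_j+\delta}\Big)^p\les1.
\]
So Proposition~\ref{prop:osc} holds with $\kappa_j^{-1/p}$ in place of $N_j$. Every point with $\kappa_j\simeq(\log(j+3))^{1-p}$ would then be DG-regular, since $\sum_j\exp(-a(\log j)^{1-1/p})=\infty$ for all $a$. This contradicts Theorem~\ref{thm:capacity}~(i).
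\end{proof}

\appendix

\section{A Cantor set of critical dimension}\label{sec:app}

Let $p<d$ and $\vartheta:=2^{-d/(d-p)}<\frac12$. Put $F_0:=[0,1]^d$. We obtain $F_{n+1}$ from $F_n$ by keeping in each cube the $2^d$ corner cubes that are smaller by the factor $\vartheta$. Thus $F_n$ consists of $2^{dn}=\vartheta^{-n(d-p)}$ disjoint cubes of side $\vartheta^n$. Let $F:=\bigcap_nF_n$. The following facts are standard, compare with \cite[Sec.~5.3]{AH}.

\begin{lemma}\label{lem:cantor}
The set $F$ satisfies \eqref{eq:tube}, and $\Capp_p(F_n;\R^d)\gtrsim n^{1-p}$ for $n\geq1$.
\end{lemma}

\begin{proof}
For $t\geq\rho$ and for $t\geq1$, the inequality \eqref{eq:tube} follows from the trivial bounds $C\rho^d$ and $C(\rho\wedge t)^d$. Otherwise choose $n$ with $\vartheta^n\simeq t$. A ball of radius $2\rho$ meets at most $C(\rho/t)^{d-p}$ cubes of $F_n$, and \eqref{eq:tube} follows.

Let $\mu$ be the normalized Lebesgue measure on $F_n$. Then $\mu(B(x,t))$ is bounded by $C\vartheta^{-np}t^d$ for $t\leq\vartheta^n$, by $Ct^{d-p}$ for $\vartheta^n\leq t\leq1$, and by $1$ for $t\geq1$. Hence
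\[
\mathcal W\mu(x):=\int_0^\infty\Big(\frac{\mu(B(x,t))}{t^{d-p}}\Big)^{\frac1{p-1}}\frac{dt}t\les n\qquad(x\in\R^d).
\]
Let $I_1$ be the Riesz potential of order $1$ and $p':=p/(p-1)$. Wolff's inequality \cite[Sec.~4.5]{AH} states that $\|I_1\mu\|_{p'}^{p'}\les\int\mathcal W\mu\,d\mu$. For $\varphi\in\mathrm C_c^\infty(\R^d)$ with $\varphi\geq1$ on $F_n$ we conclude that
\[
1\leq\int\varphi\,d\mu\les\int I_1(|\nabla\varphi|)\,d\mu\leq\|\nabla\varphi\|_p\|I_1\mu\|_{p'}\les n^{1/p'}\|\nabla\varphi\|_p.\qedhere
\]
\end{proof}

\end{document}
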